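\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry,enumitem,hyperref}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Sp{\mathbb S^2}
\def\D{\mathcal D}
\def\K{\mathcal K}
\def\M{\mathcal M}
\def\Q{\mathcal Q}
\def\St{\mathcal S}
\def\T{\mathcal T}
\def\Pa{\mathcal P}
\def\X{\mathcal X}
\def\HC{\mathcal H_C}
\def\e{\varepsilon}
\def\pa{\partial}
\def\la{\langle}
\def\ra{\rangle}
\newcommand*\diff{\mathop{}\!\mathrm{d}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On the slow oscillations of spherical galaxies\\ and the failure of uniform Landau damping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the non-linear gravitational Vlasov-Poisson system in $\R^3$ near the isotropic polytropes and the King models. There is no external field, and no symmetry is imposed on the perturbations. For perturbations of size $\e$ we determine the dynamics up to arbitrary multiples of the time $1/\e$. The orbital planes of the stars precess according to a closed equation, whether or not the linearized system has oscillating modes. We show that this equation has rigidly rotating solutions which are orbitally stable. Each of these galaxies therefore has an open set of perturbations which turn it into a slowly rotating triaxial body. The amplitude of the deformation is maintained over a number of revolutions which tends to infinity as $\e\to0$. We also show that non-linear Landau damping, at any rate independent of $\e$, fails for generic smooth perturbations.
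\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The basic set-up and main objective}

The stars of an isolated galaxy are described by a density $f=f(t,x,v)\geq0$ on phase space $\R^3\times\R^3$ which solves the gravitational Vlasov-Poisson system
\begin{equation}\label{E:VP}
\pa_tf+v\cdot\nabla_xf-\nabla U\cdot\nabla_vf=0,\qquad U(t)=U[f(t)],
\end{equation}
where
\[
U[f](x)\coloneqq-\iint\frac{f(y,v)}{|x-y|}\diff y\diff v .
\]
Does a stable galaxy come to rest after it has been disturbed, or does it keep oscillating? Had\v zi\'c, Rein, and Straub \cite{HRS} studied this question for the linearized system in spherical and planar symmetry. They determined the essential spectrum and gave a criterion for an eigenvalue in its principal gap. They verified the criterion for certain planar equilibria and, under assumptions on the period function, for certain spherical shells. What the non-linear system does over times much longer than the orbital periods was left open.

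The objective of this paper is to describe the non-linear dynamics on the first such time scale, for the classical spherical models and without any symmetry of the perturbation. We find that \emph{all} of these galaxies can oscillate. The oscillations are slow and non-radial, and the system linearized about the spherical model does not see them.

\subsection{Steady states, linearization, and stability}

We fix a steady state $f_0=\varphi(E)$, $E=\frac12|v|^2+U_0(x)$, with compact support, where
\begin{equation}\label{E:MODELS}
\varphi(E)=(E_0-E)_+^k,\quad0<k<\tfrac72,\qquad\text{or}\qquad\varphi(E)=\left(e^{E_0-E}-1\right)_+ .
\end{equation}
These are the isotropic polytropes and the King models. They are orbitally stable under general perturbations \cite{GR,LMR}. If we substitute $f=f_0+\e|\varphi'(E)|h$ into \eqref{E:VP} and keep the terms of order $\e$, we obtain
\begin{equation}\label{E:LIN}
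\pa_th+\D(h+U_h)=0,\qquad\D\coloneqq v\cdot\nabla_x-\nabla U_0\cdot\nabla_v,\qquad U_h\coloneqq U[|\varphi'|h].
\end{equation}
The natural space for $h$ is $H\coloneqq L^2(|\varphi'(E)|\diff x\diff v)$ on the support of $f_0$. For spherically symmetric $h$, the part of \eqref{E:LIN} which is odd in $v$ gives the second order equation studied in \cite{HRS}.

\subsection{Main results}

\subsubsection*{The secular equation}

Write the angular momentum as $\mathbf L=x\times v=\ell n$ with $\ell\geq0$ and $n\in\Sp$. Almost every orbit of the steady state is a rosette which is dense in an annulus orthogonal to $n$. Hence the null space of $\D$ consists of the functions of $(E,\ell,n)$. Let $\Pi$ be the orthogonal projection onto this space. In the linearized system, $G=\Pi h$ does not change in time. It polarizes the galaxy and so induces a static potential $\K G$, the even solution of
\begin{equation}\label{E:DRESSED}
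\Delta U=4\pi\int|\varphi'(E)|\,\big(G-(1-\Pi)U\big)\diff v .
\end{equation}
Theorem~\ref{T:SECULAR} shows that in the non-linear system $G$ evolves on the time scale $\tau=\e t$. As $\e\to0$ it obeys the \emph{secular equation}
\begin{equation}\label{E:SEC}
\pa_\tau G+\frac1\ell\,n\cdot(\nabla_nG\times\nabla_nW)=0,\qquad W=\Pi\K G .
\end{equation}
The result holds on every bounded interval of $\tau$. It needs no differentiability of the perturbation and no information on the non-zero spectrum of the linearized operator.

\subsubsection*{Rotating triaxial galaxies}

For every model \eqref{E:MODELS} we construct a potential
\[
V_*(x)=u(|x|)\,\frac{x_1^2-x_2^2}{|x|^2},\qquad u>0,
\]
and for every $\omega\neq0$ a solution of \eqref{E:SEC} whose potential is $V_*$, rotating about the $x_3$-axis with angular velocity $\omega$. This wave is orbitally stable for all $\tau\in\R$ (Theorem~\ref{T:STAB}). We deduce our main result, Theorem~\ref{T:ROT}:

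\begin{quote}
\emph{For every $\eta>0$ there is a non-empty set of perturbations $h$, open in the norm of $H$ and containing elements of $C_c^\infty$, with the following property. For every $\tau_0>0$ and all sufficiently small $\e$, the potential of the solution launched by $f_0+\e|\varphi'|h$ satisfies}
\[
\min_{\xi\in\R^3}\big\|\nabla\big(U(t)-U_0-\xi\cdot\nabla U_0-\e R_{\vartheta(\e t)}V_*\big)\big\|_2\leq\eta\,\e,\qquad|t|\leq\tau_0/\e .
\]
\emph{Here $R_\vartheta$ is the rotation through the angle $\vartheta$ about the $x_3$-axis, and $|\vartheta'-\omega|\leq\eta$.}
\end{quote}
The term $\xi\cdot\nabla U_0$ is a displacement of the galaxy as a whole. The set of perturbations does not depend on $\tau_0$, so the number of revolutions is unbounded as $\e\to0$. The angular velocity of the wave obeys the law
\begin{equation}\label{E:LAW}
\e\omega=\lambda\,J/I,\qquad0<\lambda<1 .
\end{equation}
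Here $J$ is the total angular momentum, $I$ is the moment of inertia of the steady state, and $\lambda$ depends only on the steady state.

\subsubsection*{The failure of uniform Landau damping}

The analogue for galaxies of the theorem of Mouhot and Villani \cite{MV} would say that small, regular perturbations of size $\e$ satisfy
\begin{equation}\label{E:DAMP}
\big\|\nabla U_\e(t,\cdot+\xi_\e(t))-\nabla U_\e^\infty\big\|_2\leq\e\,\gamma(t),\qquad t\geq0,
\end{equation}
with some limit $U_\e^\infty$, some translations $\xi_\e(t)$, and some rate $\gamma(t)\to0$ which is independent of $\e$. Theorem~\ref{T:NODAMP} shows that this is false for every model \eqref{E:MODELS} and every rate $\gamma$. It fails for all perturbations outside the zero set of one non-trivial quadratic form, and thus for an open and dense set of perturbations in $C_c^\infty$.

\subsubsection*{Scope of the results}

Our statements about \eqref{E:VP} concern times $|t|\leq\tau_0/\e$ with $\tau_0$ arbitrary, and the proofs give no rate of convergence. We do not decide whether the rotation at a fixed $\e>0$ lasts forever, or is damped on a still longer time scale. For spherically symmetric perturbations \eqref{E:SEC} is trivial, so our results do not rule out Landau damping within that class.

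\subsection{Background and motivation}

The expectation that galaxies relax by phase mixing goes back to Lynden-Bell \cite{LB}; see also \cite{BT}. The radial pulsations which motivated \cite{HRS} were observed numerically in \cite{RR18}, and a Birman-Schwinger principle for them was developed independently by Kunze \cite{Ku}. For small shells around a point mass, Had\v zi\'c, Rein, Schrecker, and Straub \cite{HRSS} found a sharp transition between oscillation and damping, and Had\v zi\'c and Schrecker \cite{HS} proved decay rates. Weder \cite{We} developed a scattering theory. These theorems are linear and assume spherical or planar symmetry.

Non-linear phase mixing has been proved by Chaturvedi and Luk \cite{CL} for small, spherically symmetric data in an external Kepler potential, over long but finite times. Related recent work treats the neighborhood of the Schwarzschild spacetime \cite{Eo} and the HMF model \cite{FRS}. For an isolated, self-gravitating galaxy under general perturbations, the strongest published non-linear result known to us is orbital stability \cite{LMR}. For homogeneous plasmas, damping is known to fail in low regularity \cite{LZ}. The obstruction found here is present however smooth the perturbation is.

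The precession of orbital planes in a nearly spherical system is known in astrophysics as vector resonant relaxation. It was introduced by Rauch and Tremaine \cite{RT}, and orbit-averaged equations have been derived formally, mostly for stars around a black hole \cite{FBC,KT,ST}. Equation \eqref{E:SEC} is of this type, with the response of the galaxy included through \eqref{E:DRESSED}.

Several of our tools come from elsewhere. The coercivity estimate is that of Lemou, M\'ehats, and Rapha\"el \cite{LMR}, and the operator in \eqref{E:DRESSED} is modeled on that of Guo and Lin \cite{GL}. That fast oscillations may drop out of a slow equation is familiar from singular limits in fluid mechanics \cite{LM,Sch}. Our waves are analogues of the Rossby-Haurwitz waves of the Euler equation on the sphere. Their stability proof adapts the use of quadratic and higher order Casimir functionals in \cite{CWZ,CG}.

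\subsection{Outline of the paper}

Section~\ref{S:STST} describes the steady states and the null space of $\D$. In Section~\ref{S:LIN} we construct $\K$ and prove the key averaging property of the linearized flow. Section~\ref{S:BOUND} shows that perturbations of size $\e$ keep this size up to times of order $1/\e$. In Section~\ref{S:SEC} we analyze and derive the secular equation. The rotating waves are treated in Section~\ref{S:WAVES}, and Landau damping in Section~\ref{S:DAMP}. Appendix~\ref{S:APP} contains a compactness lemma which handles the vacuum boundary and escaping stars.

\section{Steady states}\label{S:STST}

\subsection{The models and the function spaces}

For the existence of the steady states \eqref{E:MODELS} we refer to \cite{BFH,RR13}. The potential $U_0$ is radial and increasing, vanishes at infinity, and has bounded, continuous second derivatives. We have $E_0=U_0(R_0)<0$, where $B_{R_0}$ is the spatial support. The spatial density $\rho_0$ is strictly decreasing on $[0,R_0]$. On $B_{R_0}$ it is an analytic function of $U_0$. Hence $U_0$ is smooth on $B_{R_0}$ and analytic in $r=|x|\in\,]0,R_0[$.

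Let
\[
\Omega_0\coloneqq\{E<E_0\},\qquad\diff\mu\coloneqq|\varphi'(E)|\diff x\diff v,\qquad H\coloneqq L^2(\Omega_0,\mu).
\]
The scalar product and norm of $H$ are $\la\cdot,\cdot\ra$ and $\|\cdot\|$. Functions on $\Omega_0$ are extended by $0$, and functions of $x$ are viewed as functions on $\Omega_0$. Integration in polar coordinates in $v$ gives
\begin{equation}\label{E:WEIGHT}
m(x)\coloneqq\int|\varphi'(E)|\diff v\leq C,\qquad
\int_{\Omega_0}\frac{\diff\mu}\ell=2\pi^2\int_{B_{R_0}}\frac{\varphi(U_0(x))}{|x|}\diff x<\infty .
\end{equation}
Thus for $1\leq q\leq\infty$ the space $L^q(B_{R_0})$ embeds into $L^q(\mu)$, and the spatial density $\int|\varphi'|h\diff v$ is bounded in $L^q$ by $C\|h\|_{L^q(\mu)}$. In particular, $h\mapsto U_h$ is bounded from $H$ to $H^2(B_{R_0})$ and compact from $H$ to $\dot H^1=\dot H^1(\R^3)$, and
\begin{equation}\label{E:POISSON}
\frac1{4\pi}\int\nabla U_h\cdot\nabla V\diff x=-\la h,V\ra,\qquad V\in\dot H^1 .
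\end{equation}
We discard infinitesimal translations by means of the seminorm
\[
[V]\coloneqq\min_{V'\in Z}\|\nabla(V-V')\|_2,\qquad Z\coloneqq\{\xi\cdot\nabla U_0\mid\xi\in\R^3\}.
\]
The elements of $Z$ are odd, so $[V]=\|\nabla V\|_2$ if $V$ is even.

We use the bracket $\{a,b\}=\nabla_xa\cdot\nabla_vb-\nabla_va\cdot\nabla_xb$, so that $\D=\{\cdot,E\}$. The characteristic flow of the steady state induces a unitary group on $H$, and we let $\D$ be its skew-adjoint generator. The dense subspace $C_c^\infty(\Omega_0)$ is invariant under this group and is therefore a core for $\D$.

\subsection{The null space of the transport operator}

The effective potential $\Psi_\ell(r)=U_0(r)+\ell^2/(2r^2)$ has a unique critical point $r_\ell$, because $r^3U_0'$ is strictly increasing. The set
\[
\Pa\coloneqq\{p=(E,\ell)\mid\ell>0,\ \Psi_\ell(r_\ell)<E<E_0\}
\]
is open and connected, and almost every point of $\Omega_0$ has $(E,\ell)\in\Pa$. For $p\in\Pa$ the radius $r_p(t)$ of a star is periodic with some period $T(p)$. During one period the star advances through an angle $\beta(p)$ in its orbital plane.

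\begin{lemma}\label{L:IRR}
The number $\beta(p)/2\pi$ is irrational for almost every $p\in\Pa$.
\end{lemma}

\begin{proof}
The orbits stay in $0<r<R_0$, where the equations of motion are analytic, and the radial velocity has a simple zero at the pericenter. By the implicit function theorem, $T$ and $\beta$ are analytic on $\Pa$. It therefore suffices to show that $\beta$ is not constant. As $E\downarrow\Psi_\ell(r_\ell)$,
\[
\beta(E,\ell)\to\frac{2\pi\ell}{r_\ell^2\sqrt{\Psi_\ell''(r_\ell)}}=2\pi\left(1+\frac{4\pi r_\ell\,\rho_0(r_\ell)}{U_0'(r_\ell)}\right)^{-1/2}.
\]
The last fraction is less than $3$ since $\rho_0$ is strictly decreasing. It tends to $3$ as $\ell\to0$, since then $r_\ell\to0$.
\end{proof}

By rotational invariance, the image of $\mu$ under $(x,v)\mapsto(p,n)$ is a product measure $\nu\otimes\diff n$. Here $\diff n$ is the normalized measure on $\Sp$, and $\nu$ is finite and absolutely continuous on $\Pa$. We write
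\[
H_0\coloneqq\ker\D,\qquad\T\coloneqq C_c^\infty(\Pa\times\Sp)\subset C_c^\infty(\Omega_0),\qquad\bar u(p)\coloneqq\frac1{T(p)}\int_0^{T(p)}u(r_p(t))\diff t .
\]
The orthogonal projections onto $H_0$ and onto the functions of $E$ alone are denoted by $\Pi$ and $\Pi_E$. For functions of $(p,n)$ the commutation relations of $\mathbf L=(L_1,L_2,L_3)$ give
\begin{equation}\label{E:BRACKET}
\{a,b\}=\ell^{-1}\,n\cdot(\nabla_na\times\nabla_nb).
\end{equation}

\begin{prop}\label{P:KERNEL}
\begin{enumerate}[label=(\alph*)]
\item $H_0=L^2(\Pa\times\Sp,\nu\otimes\diff n)$, and $\Pi$ is the conditional expectation given $(p,n)$.
\item If $V=V(x)$ is odd, then $\Pi V=0$. If $Y$ is a spherical harmonic of degree $j$ and $P_j$ is the Legendre polynomial, then
\begin{equation}\label{E:FUNK}
\Pi\big(u(r)Y(x/r)\big)=P_j(0)\,\bar u(p)\,Y(n).
\end{equation}
\item For $V=V(x)$ and $2\leq q\leq\infty$,
\begin{equation}\label{E:ANG}
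\|\nabla_n\Pi V\|_{L^q(\mu)}\leq C\|\nabla V\|_{L^q(B_{R_0})},\qquad\|\nabla_n^2\Pi V\|_{L^q(\mu)}\leq C\|V\|_{W^{2,q}(B_{R_0})}.
\end{equation}
\item For $\psi\in\T$ the operator $X_\psi\coloneqq\{\psi,\cdot\}$ generates a unitary group on $H$ which commutes with that of $\D$. Every $V\in\dot H^1$ lies in its domain, and
\[
X_\psi V=-\nabla_v\psi\cdot\nabla V,\qquad\Pi X_\psi V=\{\psi,\Pi V\}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
The flow of $E$ and the rotations about the axis $n$, which form the flow of $\ell$, commute and preserve $\mu$. Together they act transitively on each level set of $(p,n)$, which is a two-dimensional torus. The conditional measure of $\mu$ on this torus is therefore the uniform one. The flow of $E$ over the time $T(p)$ is the rotation through $\beta(p)$. By Lemma~\ref{L:IRR} it follows that the flow of $E$ is ergodic on almost every torus, which proves (a).

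Consequently, $\Pi V(p,n)$ is obtained by averaging $V$ over the circle of radius $r_p(t)$ orthogonal to $n$, and then over $t$. The Funk-Hecke formula gives (b). The generators of rotations act as $x\times\nabla$ on functions of $x$ and as $n\times\nabla_n$ on $H_0$. They commute with $\Pi$, which is a contraction on $L^q(\mu)$. This gives (c).

The Hamiltonian flow of $\psi\in C_c^\infty(\Omega_0)$ is complete. Since $\{\psi,E\}=0$, it preserves $\mu$ and commutes with the flow of $E$, and hence with $\Pi$. This proves (d) for smooth $V$. The general case follows by approximation in $H^1(B_{R_0})$, using \eqref{E:ANG}.
\end{proof}

\section{Linearization}\label{S:LIN}

\subsection{Stationary solutions and the quadratic energy}

We rely on the generalized Antonov inequality of \cite[Section~3]{LMR}, which we restate in our normalization of the Poisson equation.

\begin{prop}[Lemou, M\'ehats, Rapha\"el]\label{P:LMR}
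The quadratic form
\[
q(V)\coloneqq\frac1{4\pi}\|\nabla V\|_2^2-\|(1-\Pi_E)V\|^2
\]
on $\dot H^1$ vanishes on $Z$, and $q(V)\geq c\,[V]^2$ for some $c>0$.
\end{prop}

We define
\[
a(V,V')\coloneqq\frac1{4\pi}\int\nabla V\cdot\nabla V'\diff x-\la(1-\Pi)V,V'\ra,\qquad
\Q(h)\coloneqq\frac12\|h\|^2-\frac1{8\pi}\|\nabla U_h\|_2^2 .
\]
Since $a(V,V)\geq q(V)$, the form $a$ is coercive on even functions. Even and odd functions are $a$-orthogonal, and $\la G,V\ra=0$ if $G\in H_0$ and $V$ is odd. Hence for $G\in H_0$ there is a unique even $\K G\in\dot H^1$ such that
\begin{equation}\label{E:KDEF}
a(\K G,V)=-\la G,V\ra,\qquad V\in\dot H^1 .
\end{equation}
This is the weak form of \eqref{E:DRESSED}. We put
\[
\St G\coloneqq G-(1-\Pi)\K G,\qquad\M G\coloneqq-\Pi\K G .
\]
The operators $\K$, $\St$, and $\M$ are bounded and commute with rotations.

\begin{lemma}\label{L:K}
Let $G\in H_0$ and $h\in H$.
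\begin{enumerate}[label=(\alph*)]
\item $U_{\St G}=\K G$, and $\St G$ is a stationary solution of \eqref{E:LIN}. If $h+U_h\in H_0$ and $\Pi h=G$, then $U_h-\K G\in Z$.
\item $\K\colon H_0\to\dot H^1$ is compact, and $\M$ is compact, symmetric, and non-negative on $H_0$. For $2\leq q<\infty$,
\[
\|\K G\|_{H^2(B_{R_0})}\leq C\|G\|,\quad
\|\K G\|_{C^{1,1/2}(\overline B_{R_0})}\leq C\|G\|_\infty,\quad
\|\K G\|_{W^{2,q}(B_{R_0})}\leq Cq\|G\|_\infty .
\]
\item If $\Pi h=G$, then $\Q(h)=\frac12\|G\|^2-\frac12\la G,\M G\ra+\Q(h-\St G)$.
\item If $\Pi_Eh=0$, then $\Q(h)\geq\frac c2[U_h]^2$, and $\Q(h)=0$ implies $h\in Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first claim follows by comparing \eqref{E:KDEF} with \eqref{E:POISSON}. Moreover, $\St G+\K G=G-\M G\in H_0$. If $h+U_h\in H_0$ and $\Pi h=G$, then $h=G-(1-\Pi)U_h$, so $U_h$ solves \eqref{E:KDEF}. Hence $q(U_h-\K G)\leq a(U_h-\K G,U_h-\K G)=0$.

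(b) Compactness and the $H^2$-bound follow from $\K G=U_{\St G}$, and $\la G',\M G\ra=a(\K G',\K G)$. The $H^2$-bound controls $\K G$ in $L^\infty(B_{R_0})$, so $\|\St G\|_\infty\leq C\|G\|_\infty$. The other bounds now follow from the Calder\'on-Zygmund inequality.

(c) By \eqref{E:POISSON} the bilinear form of $\Q$ is $\frac12\la h_1,h_2+U_{h_2}\ra$. It remains to use $\St G+\K G=G-\M G\in H_0$ and $\Pi(h-\St G)=0$.

(d) With $V=U_h$, \eqref{E:POISSON} and $\Pi_Eh=0$ give
\[
\Q(h)=\frac12\|h\|^2+\la h,V\ra+\frac1{8\pi}\|\nabla V\|_2^2=\frac12\|h+(1-\Pi_E)V\|^2+\frac12q(V).
\]
If this vanishes, then $V\in Z$, hence $\Pi_EV=0$ and $h=-V$.
\end{proof}

\subsection{Averaging along the linearized flow}

By a solution of \eqref{E:LIN} we mean a weakly continuous curve $h$ in $H$ with
\begin{equation}\label{E:LINWEAK}
\frac{\diff}{\diff s}\la h,\psi\ra=\la h+U_h,\D\psi\ra
\end{equation}
for all $\psi\in C_c^\infty(\Omega_0)$, and hence for all $\psi$ in the domain of $\D$. Clearly $\Pi h$ is constant. The next result shows that the fast motion exerts no mean torque on the orbital planes. This is the reason why \eqref{E:SEC} is closed.

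\begin{prop}\label{P:AVG}
Fix $G\in H_0$, $\psi\in\T$, and $M>0$. As $S\to\infty$,
\begin{gather}
\left[\frac1S\int_0^SU_{h(s)}\diff s-\K G\right]\to0,\label{E:AVG1}\\
\frac1S\int_0^S\la h(s),X_\psi U_{h(s)}\ra\diff s\to\la G,\{\psi,\Pi\K G\}\ra,\label{E:AVG2}
\end{gather}
uniformly over all solutions of \eqref{E:LIN} on $[0,S]$ with $\Pi h=G$ and $\|h(s)\|\leq M$.
\end{prop}

\begin{proof}
Take $S_j\to\infty$ and any such solutions, and let $\bar h_j$ be their time averages. Along a subsequence, $\bar h_j\rightharpoonup\bar h$ in $H$ and $U_{\bar h_j}\to U_{\bar h}$ in $\dot H^1$. Averaging \eqref{E:LINWEAK} shows that $\bar h+U_{\bar h}\in H_0$, and $\Pi\bar h=G$. Lemma~\ref{L:K}~(a) now gives \eqref{E:AVG1}.

Abbreviate $X=X_\psi$ and $U=U_{h(s)}$, and split
\[
\la h,XU\ra=\la G,\{\psi,\Pi U\}\ra+\la h,(1-\Pi)XU\ra .
\]
The first term is a continuous linear functional of $U\in\dot H^1$ which vanishes on $Z$. By \eqref{E:AVG1} its average tends to the right-hand side of \eqref{E:AVG2}. We must show that the average of the second term tends to $0$.

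The skew-adjoint operators $X$ and $\D$ generate commuting groups and so have a joint spectral calculus. For $N\geq1$ let $\Pi_N$ be the spectral projection onto
\[
\{|X|\leq N,\ 1/N\leq|\D|\leq N\},\qquad\text{and put}\quad A_N\coloneqq X\D^{-1}\Pi_N .
\]
Both operators preserve real-valued functions. The operator $A_N$ is symmetric with norm at most $N^2$, and $\D A_N=X\Pi_N$ is bounded and skew-symmetric. By \eqref{E:LINWEAK}, the curve $\Pi_Nh$ is Lipschitz in $H$ with derivative $-\D\Pi_N(h+U)$. Therefore
\[
\frac{\diff}{\diff s}\frac12\la h,A_Nh\ra=\la X\Pi_Nh,h+U\ra=-\la h,\Pi_NXU\ra .
\]
Hence the average of $\la h,\Pi_NXU\ra$ over $[0,S]$ is at most $N^2M^2/S$ in modulus. Finally, $\Pi_N\to1-\Pi$ strongly as $N\to\infty$. The convergence is uniform on the set $\{XU_h\mid\|h\|\leq M\}$, which is relatively compact in $H$. We first choose $N$ large and then let $S\to\infty$.
\end{proof}

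\section{Bounds for the non-linear system}\label{S:BOUND}

\subsection{Admissible perturbations}

Non-negative, bounded, compactly supported data launch a unique global solution of \eqref{E:VP} whose support is bounded on bounded time intervals \cite{LP,Lo}. This solution is continuous in $L^1$ and is transported by a measure-preserving flow. It conserves momentum, energy, and all Casimir functionals $\int\Gamma(f)$.

Let $\Phi(s)=\frac k{k+1}s^{1+1/k}$ for the polytropes and $\Phi(s)=(1+s)\ln(1+s)-s$ for the King models. Then $\Phi'(f_0)=(E_0-E)_+$. We measure perturbations by
\[
d(f)\coloneqq\int_{\R^6}\mathfrak d\diff x\diff v,\qquad
\mathfrak d\coloneqq\Phi(f)-\Phi(f_0)-\Phi'(f_0)(f-f_0)+(E-E_0)_+f\geq0 .
\]
The energy-Casimir functional
\[
\HC(f)\coloneqq\int_{\R^6}\left(\tfrac12|v|^2f+\Phi(f)-E_0f\right)\diff x\diff v-\frac1{8\pi}\|\nabla U[f]\|_2^2
\]
is conserved and translation invariant, and
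\begin{equation}\label{E:EC}
\HC(f)-\HC(f_0)=d(f)-\frac1{8\pi}\|\nabla U[f]-\nabla U_0\|_2^2 .
\end{equation}

\begin{defn}\label{D:ADM}
A family $(\mathring f_\e)_{0<\e<\e_0}$ of non-negative, uniformly bounded, compactly supported data is \emph{admissible with profile} $\mathring h\in L^\infty(\Omega_0)$ if $\int v\mathring f_\e=0$ and, as $\e\to0$,
\[
\e^{-1}(\mathring f_\e-f_0)\to|\varphi'|\mathring h\ \text{ in the sense of distributions},\qquad\e^{-2}d(\mathring f_\e)\to\tfrac12\|\mathring h\|^2 .
\]
We denote the corresponding solutions by $f_\e$, their potentials by $U_\e$, and write
\[
g_\e\coloneqq\e^{-1}(f_\e-f_0),\qquad V_\e\coloneqq\e^{-1}(U_\e-U_0).
\]
\end{defn}

The vanishing of the momentum is a choice of inertial frame. The basic example is $\mathring f_\e=f_0+\e|\varphi'|\mathring h$, where $\mathring h$ is bounded, has compact support in $\Omega_0$, and satisfies $\la\mathring h,v\ra=0$. This family is admissible because $\Phi''(f_0)|\varphi'|=1$ on $\Omega_0$. In particular we may take any $\mathring h$ in
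\[
\X\coloneqq\{h\in C_c^\infty(\Omega_0)\mid\la h,v\ra=0\}.
\]
From now on we make constant use of Lemma~\ref{L:COMP} and of the notion of convergence to a profile introduced there. That lemma and \eqref{E:EC} show that for an admissible family
\begin{equation}\label{E:ECLIM}
\e^{-2}\big(\HC(\mathring f_\e)-\HC(f_0)\big)\to\Q(\mathring h).
\end{equation}

\subsection{The size of the perturbation}

\begin{prop}\label{P:BOUND}
For every admissible family and every $\tau_0>0$ there is a constant $C$ such that $d(f_\e(t))\leq C\e^2$ for $|t|\leq\tau_0/\e$ and all sufficiently small $\e$.
\end{prop}

\begin{proof}
Let $f^b(x,v)\coloneqq f(x+b,v)$ and let $\rho$ be the spatial density of $f\neq0$. Up to a term independent of $b\in\R^3$, $d(f^b)$ equals $F(b)\coloneqq\int U_0(x-b)\rho(x)\diff x$. The function $F$ is negative and tends to $0$ at infinity. Hence $d_*(f)\coloneqq\min_bd(f^b)$ is attained. At a minimizer $b$ we have $\nabla F(b)=0$. Since also $\int\nabla U_0\,f_0=0$ and $D^2U_0$ is bounded,
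\begin{equation}\label{E:MIN}
\int\nabla U_0\,(f^b-f_0)\diff x\diff v=0,\qquad d(f)\leq d_*(f)+C\|f\|_1|b|^2 .
\end{equation}

\smallskip\noindent\emph{Step 1: $d_*(f_\e(t))\leq C\e^2$ for all $t\in\R$ and all small $\e$.}
Suppose this is false. The function $t\mapsto d_*(f_\e(t))$ is continuous and is $O(\e^2)$ at $t=0$. Hence there are $\e_j\to0$ and times $t_j$ such that $\delta_j^2\coloneqq d_*(f_{\e_j}(t_j))$ satisfies $\delta_j\to0$ and $\e_j/\delta_j\to0$. Let $f_j$ be a minimizing translate of $f_{\e_j}(t_j)$. Along a subsequence, $(f_j-f_0)/\delta_j$ converges to a profile $h$ with $\frac12\|h\|^2\leq1$. By \eqref{E:EC} and \eqref{E:ECLIM}, $\frac1{8\pi}\|\nabla U_h\|_2^2=1$. Thus $h\neq0$ and $\Q(h)\leq0$.

For $\chi\in C_c^\infty(]-\infty,E_0[)$ let $\Gamma(s)\coloneqq\int_0^s\chi(E_0-\Phi'(\sigma))\diff\sigma$. Then $\Gamma'(f_0)=\chi(E)$ and $|\Gamma''|\leq\|\chi'\|_\infty\Phi''$, so that
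\[
\left|\int\big(\Gamma(f)-\Gamma(f_0)-\chi(E)(f-f_0)\big)\diff x\diff v\right|\leq\|\chi'\|_\infty\,d(f).
\]
We apply this to $f_j$ and to $\mathring f_{\e_j}$, which have the same value of $\int\Gamma(f)$. We obtain $\int\chi(E)(f_j-f_0)=O(\e_j+\delta_j^2)$. Hence $\Pi_Eh=0$, and Lemma~\ref{L:K}~(d) gives $h\in Z$. But \eqref{E:MIN} shows that $h$ is orthogonal to $Z$ in $H$. So $h=0$, a contradiction.

\smallskip\noindent\emph{Step 2: the position of the center.}
Let $b(t)$ be any minimizer at time $t$. By Step~1 and Lemma~\ref{L:COMP}~(a),
\begin{equation}\label{E:TAIL}
\|f_\e(t)^{b(t)}-f_0\|_1\leq C\e,\qquad\int_{|x-b(t)|>R_0+1}(1+|v|^2)f_\e(t)\diff x\diff v\leq C\e^2 .
\end{equation}
Let $\e$ be small. The first bound and the continuity of $f_\e$ in $L^1$ imply that $|b(0)|<1$, and that $|b(t)-b(t')|<1$ whenever $t'$ is close enough to $t$.

Choose $\zeta\in C_c^\infty(\R^3;\R^3)$ with $\zeta(x)=x$ for $|x|\leq R_0+3$, and let $y(t)\coloneqq\int\zeta(x)f_\e(t)$. Then $y(0)=O(\e)$. As long as $|b(t)|\leq2$, \eqref{E:TAIL} and the vanishing of the momentum give
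\[
y(t)=\|f_0\|_1\,b(t)+O(\e),\qquad\dot y(t)=\int\big((v\cdot\nabla)\zeta-v\big)f_\e(t)\diff x\diff v=O(\e^2).
\]
Hence $|b(t)|\leq C(\e+\e^2|t|)$. For $|t|\leq\tau_0/\e$ and small $\e$ this is less than $1$, so by continuation the bound holds on the whole interval. The second relation in \eqref{E:MIN} completes the proof.
\end{proof}

\section{The secular equation}\label{S:SEC}

\subsection{Conservation laws and uniqueness}

\begin{defn}
A \emph{solution of the secular equation} is a weakly continuous curve $G\colon\R\to H_0$ with $\mathring G\coloneqq G(0)\in L^\infty$ such that, with $W\coloneqq\Pi\K G=-\M G$,
\begin{equation}\label{E:SECWEAK}
\la G(\tau),\psi\ra=\la\mathring G,\psi\ra+\int_0^\tau\la G(\sigma),\{\psi,W(\sigma)\}\ra\diff\sigma,\qquad\tau\in\R,\ \psi\in\T .
\end{equation}
\end{defn}

We write $G^0(p)\coloneqq\int G(p,n)\diff n$ for the spherical mean.

\begin{prop}\label{P:SEC}
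Let $G$ be a solution of the secular equation.
\begin{enumerate}[label=(\alph*)]
\item For every $\tau$ and almost every $p$, the functions $G(\tau,p,\cdot)$ and $\mathring G(p,\cdot)$ are equimeasurable on $\Sp$. In particular, $G^0$, $\|G\|$, and $\|G\|_\infty$ are conserved, and $G\in C(\R;H_0)$.
\item Equation \eqref{E:SECWEAK} holds, with a continuous integrand, for all $\psi\in H_0$ such that $\psi$ and $\nabla_n\psi$ are bounded. The quantities $\la G,\M G\ra$ and $\la G,L_3\ra$ are conserved.
\item If $\mathring G$ is independent of $n$ for $\ell<\ell_0$, for some $\ell_0>0$, then $G$ is the only solution with this datum.
\end{enumerate}
\end{prop}

\begin{proof}
(a) We test \eqref{E:SECWEAK} with products of a function of $p$ and a function of $n$. This shows that for almost every $p$,
\begin{equation}\label{E:SPHERE}
\pa_\tau G+\operatorname{div}_n(\mathbf b\,G)=0\quad\text{on }\R\times\Sp,\qquad\mathbf b\coloneqq\ell^{-1}\nabla_nW\times n,
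\end{equation}
with the bounded initial value $\mathring G(p,\cdot)$. The field $\mathbf b$ is divergence free. By Lemma~\ref{L:K}~(b), \eqref{E:ANG}, and Fubini's theorem, $\mathbf b\in L^2_{loc}(\R;H^1(\Sp))$ and $G\in L^2_{loc}(\R;L^2(\Sp))$ for almost every $p$. These conditions suffice for the commutator lemma of DiPerna and Lions \cite{DL}, which is local and applies in charts. So the solution of \eqref{E:SPHERE} is renormalized, unique, and bounded. It has a representative which is continuous in $L^1(\Sp)$ and whose distribution function is constant in time. For each $\tau$ this representative equals $G(\tau,p,\cdot)$ for almost every $p$, since both satisfy the integrated form of \eqref{E:SPHERE}. Finally, weak continuity and the constancy of the norm give strong continuity.

(b) The curve $\K G$ is continuous in $\dot H^1$ and bounded in $C^{1,1/2}(\overline B_{R_0})$. Hence it is continuous in $C^1(\overline B_{R_0})$, and $\nabla_nW$ is continuous in $L^\infty$ by \eqref{E:ANG}. We test \eqref{E:SPHERE} with $\psi(p,\cdot)$ and integrate in $p$, which is allowed since $1/\ell\in L^1(\nu)$ by \eqref{E:WEIGHT}. This gives the first claim; the integrand is continuous by dominated convergence.

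Let $w(\tau)\coloneqq\la G(\tau),W(\tau)\ra$. The symmetry of $\M$ and $\{W,W\}=0$ imply
\begin{align*}
w(\tau')-w(\tau)&=\la G(\tau')-G(\tau),W(\tau')+W(\tau)\ra\\
&=\int_\tau^{\tau'}\big\la G(\sigma),\{W(\tau')+W(\tau)-2W(\sigma),W(\sigma)\}\big\ra\diff\sigma=o(|\tau'-\tau|).
\end{align*}
Thus $w$ is constant. Next, let $R_\vartheta$ denote the rotation of functions through the angle $\vartheta$ about the $x_3$-axis, so that $\pa_\vartheta R_\vartheta F=-\{R_\vartheta F,L_3\}$. Since $\M$ is symmetric and commutes with $R_\vartheta$, the function $\vartheta\mapsto\la G,R_\vartheta\M G\ra$ is even. Its derivative at $0$ vanishes, that is, $\la G,\{L_3,W\}\ra=0$. Hence $\la G,L_3\ra$ is constant.

(c) We use Yudovich's argument \cite{Yu}. Let $G_1,G_2$ be two solutions with fields $\mathbf b_1,\mathbf b_2$. By (a), $G_1-G_2$ is bounded, has spherical mean zero, and vanishes for $\ell<\ell_0$. Let $\chi\coloneqq(-\Delta_n)^{-1}(G_1-G_2)$ and $y\coloneqq\|\nabla_n\chi\|^2$. Then $\nabla_n\chi$ is bounded. By \eqref{E:SPHERE}, $y$ is Lipschitz, and an integration by parts gives
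\begin{align*}
\tfrac12y'&=\int\big(-\Delta_n\chi\;\mathbf b_1+G_2(\mathbf b_1-\mathbf b_2)\big)\cdot\nabla_n\chi\diff\mu\\
&\leq C\int_{\ell\geq\ell_0}\big(|\nabla_n\mathbf b_1||\nabla_n\chi|^2+|\mathbf b_1-\mathbf b_2||\nabla_n\chi|\big)\diff\mu .
\end{align*}
The operator $\M$ commutes with $\Delta_n$, and $\Delta_n\M$ is bounded. Hence $\|\nabla_n\M(G_1-G_2)\|\leq Cy^{1/2}$. Moreover, $\nabla_n\mathbf b_1$ is bounded by $Cq$ in $L^q(\{\ell\geq\ell_0\},\mu)$. H\"older's inequality yields $y'\leq Cq\,y^{1-1/q}$ for all $q\geq2$, and so $y(\tau)\leq(C\tau)^q$. Letting $q\to\infty$ gives $y=0$ for $0\leq\tau<1/C$. We iterate this, and argue in the same way for $\tau<0$.
\end{proof}

\subsection{Derivation from the Vlasov-Poisson system}

\begin{theorem}[Secular dynamics]\label{T:SECULAR}
Let $f_0$ be a steady state of the form \eqref{E:MODELS}. Consider an admissible family with profile $\mathring h$, and let $\mathring G\coloneqq\Pi\mathring h$. Every sequence $\e\to0$ has a subsequence along which the following holds, for some solution $G$ of the secular equation with datum $\mathring G$.
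\begin{enumerate}[label=(\alph*)]
\item For every bounded $\psi\in H_0$, locally uniformly in $\tau\in\R$,
\[
\int g_\e(\tau/\e)\,\psi\diff x\diff v\to\la G(\tau),\psi\ra .
\]
\item For all $\tau_1<\tau_2$,
\[
\left[\int_{\tau_1}^{\tau_2}\big(V_\e(\tau/\e)-\K G(\tau)\big)\diff\tau\right]\to0 .
\]
\item For every $\tau_0>0$, with $C$ depending only on $f_0$,
\[
\limsup_{\e\to0}\ \sup_{|\tau|\leq\tau_0}\big[V_\e(\tau/\e)-\K G(\tau)\big]\leq C\|\mathring h-\St\mathring G\| .
\]
\end{enumerate}
If $\mathring G$ is independent of $n$ for small $\ell$, then $G$ is unique and no subsequence is needed.
\end{theorem}

\begin{proof}
For $\psi\in C_c^\infty(\Omega_0)$, the Vlasov equation and an integration by parts give
\begin{equation}\label{E:EXACT}
\frac{\diff}{\diff t}\int g_\e\psi=\int\big(g_\e+|\varphi'|V_\e\big)\D\psi+\e B_\e(t),\qquad B_\e(t)\coloneqq-\int g_\e\,\nabla_v\psi\cdot\nabla V_\e .
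\end{equation}
By Proposition~\ref{P:BOUND} and Lemma~\ref{L:COMP}~(a), all integrals in \eqref{E:EXACT} are bounded uniformly for $|t|\leq\tau_0/\e$. By Lemma~\ref{L:COMP}~(b), for any such times $t_\e$ the functions $g_\e(t_\e)$ converge along a subsequence to a profile $h$, with $\|h\|\leq M=M(\tau_0)$.

\smallskip\noindent\emph{Step 1: the slow component.}
For $\psi\in\T$ we have $\D\psi=0$. Thus \eqref{E:EXACT} becomes
\begin{equation}\label{E:SLOW}
\int g_\e(\tau/\e)\psi=\int g_\e(0)\psi+\int_0^\tau B_\e(\sigma/\e)\diff\sigma ,
\end{equation}
and the left-hand side is locally Lipschitz in $\tau$, uniformly in $\e$. We pass to a subsequence along which it converges locally uniformly, for all $\psi$ in a countable subset of $\T$ which is dense in $H_0$.

Suppose $\e t_\e\to\tau$, and let $h$ be a limiting profile of $g_\e(t_\e)$. Then $\Pi h$ depends only on $\tau$, and we call it $G(\tau)$. The curve $G$ is locally bounded and weakly continuous, $G(0)=\mathring G$, and (a) holds.

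\smallskip\noindent\emph{Step 2: time windows of fixed length.}
Fix $\tau\in\R$ and $S>0$. By \eqref{E:EXACT}, the functions $s\mapsto\int g_\e(\tau/\e+s)\psi$ are equicontinuous on $[0,S]$ for each $\psi\in C_c^\infty(\Omega_0)$. So every subsequence has a further subsequence along which $g_\e(\tau/\e+s)$ converges to a profile $h(s)$ for every $s\in[0,S]$. The term $\e B_\e$ in \eqref{E:EXACT} vanishes in the limit. Hence $h$ solves the linearized equation \eqref{E:LINWEAK}, and $\Pi h(s)=G(\tau)$ by Step~1.

The functions $g_\e$ converge weakly in $L^2_{loc}(\Omega_0)$, and the fields $\nabla V_\e$ converge strongly in $L^2$. Therefore, for $\psi\in\T$,
\[
B_\e(\tau/\e+s)\to\la h(s),X_\psi U_{h(s)}\ra .
\]
Dominated convergence and Proposition~\ref{P:AVG} now show that for every $\tau$,
\begin{equation}\label{E:WINDOW}
\lim_{S\to\infty}\limsup_{\e\to0}\left|\frac1S\int_0^SB_\e(\tau/\e+s)\diff s-\la G(\tau),\{\psi,W(\tau)\}\ra\right|=0 .
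\end{equation}
Replacing $B_\e(\sigma/\e)$ in \eqref{E:SLOW} by its average over a window of length $S$ changes the integral by $O(\e S)$. We let $\e\to0$ and then $S\to\infty$, using \eqref{E:WINDOW}, Fatou's lemma, and dominated convergence. The result is \eqref{E:SECWEAK}. The same argument with $V_\e$ in place of $B_\e$, and \eqref{E:AVG1} in place of \eqref{E:AVG2}, proves (b).

\smallskip\noindent\emph{Step 3: the fast component.}
Let $\e t_\e\to\tau$, and let $h$ be a limiting profile of $g_\e(t_\e)$. By Lemma~\ref{L:COMP}~(b), \eqref{E:EC}, and \eqref{E:ECLIM}, we have $\Q(h)\leq\Q(\mathring h)$. By Proposition~\ref{P:SEC}, both $\|G\|$ and $\la G,\M G\ra$ are conserved. Parts (c) and (d) of Lemma~\ref{L:K} therefore give
\[
\frac c2\,[U_h-\K G(\tau)]^2\leq\Q\big(h-\St G(\tau)\big)\leq\Q\big(\mathring h-\St\mathring G\big)\leq\frac12\|\mathring h-\St\mathring G\|^2 .
\]
Since $V_\e(t_\e)\to U_h$ and $\K G(\e t_\e)\to\K G(\tau)$ in $\dot H^1$, this proves (c). The last assertion follows from Proposition~\ref{P:SEC}~(c).
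\end{proof}

\section{Existence of non-linear oscillations}\label{S:WAVES}

\subsection{Rotating waves}

Let $H_0'\coloneqq\{G\in H_0\mid G^0=0\}$. This space is invariant under $\M$.

\begin{lemma}\label{L:TOP}
The largest eigenvalue $\lambda$ of $\M$ on $H_0'$ lies in $]0,1[$. There is a bounded function $u>0$ on $]0,\infty[$ such that its eigenspace is
\[
\mathcal E=\{\Pi V_Q\mid Q\in\R^{3\times3}\text{ symmetric},\ \operatorname{tr}Q=0\},\qquad V_Q(x)\coloneqq u(r)\,\frac{x\cdot Qx}{r^2}.
\]
Moreover, $\Pi V_Q=-\frac12\bar u(p)\,n\cdot Qn$ and $\K\Pi V_Q=-\lambda V_Q$.
\end{lemma}

\begin{proof}
By \eqref{E:KDEF}, the eigenfunctions of $\M$ on $H_0'$ with an eigenvalue $\lambda'\neq0$ are the functions $\Pi V$, where $V\neq0$ is even, has no radial part, and satisfies
\[
\lambda'a(V,\cdot)=\la\Pi V,\Pi\,\cdot\ra .
\]
In this case $\K\Pi V=-\lambda'V$. For even $V$ without radial part we have $\Pi_EV=0$, and hence $a(V,V)=q(V)+\|\Pi V\|^2$, where $q$ is coercive. Thus $\lambda=\kappa/(1+\kappa)$, where $\kappa$ is the maximum of $\|\Pi V\|^2/q(V)$ over such $V$. The maximum is attained by compactness, and the eigenfunctions correspond to the maximizers.

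Both quadratic forms are diagonal with respect to spherical harmonics. If $V=u(r)Y(x/r)$, where $Y$ has even degree $j\geq2$ and mean square $1$, then \eqref{E:FUNK} gives
\[
\|\Pi V\|^2=P_j(0)^2\int\bar u^2\diff\nu,\qquad
q(V)=q_j(u)\coloneqq\int_0^\infty\left(u'^2+\frac{j(j+1)}{r^2}u^2-4\pi m\,u^2\right)r^2\diff r .
\]
In particular $\kappa>0$. We have $q_j\geq q_2$, and $|P_j(0)|<|P_2(0)|=\frac12$ for $j\geq4$. So the maximizers have degree $2$, and their radial profiles maximize $\int\bar u^2\diff\nu/q_2(u)$.

If $u$ is such a profile, then so is $|u|$, since $q_2(|u|)=q_2(u)$ and $|\bar u|\leq\overline{|u|}$. The Euler-Lagrange equation shows that $w=|u|$ satisfies
\[
-w''-\frac2rw'+\frac6{r^2}w\geq0
\]
weakly on $]0,\infty[$. By the strong maximum principle, $u$ has no zero. Two linearly independent profiles would have a non-trivial combination vanishing at $r=1$. Hence $u$ is unique up to a factor. It is bounded by Lemma~\ref{L:K}~(b), and because $V_Q$ is harmonic outside $\overline B_{R_0}$ and vanishes at infinity.
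\end{proof}

Fix $\omega\neq0$ and define
\begin{equation}\label{E:WAVE}
Q_*\coloneqq\operatorname{diag}(1,-1,0),\quad V_*\coloneqq V_{Q_*},\quad G_*\coloneqq\frac{\omega L_3-\Pi V_*}\lambda,\quad h_*\coloneqq\St G_* .
\end{equation}
Since $L_3$ is odd in $v$, we have $\K L_3=0$. Hence $\K G_*=V_*$ and $\Pi\K G_*=\omega L_3-\lambda G_*$. It follows that $\{G_*,\Pi\K G_*\}=\omega\{G_*,L_3\}$, and so
\[
G(\tau)=R_{\omega\tau}G_*
\]
solves the secular equation, with potential $R_{\omega\tau}V_*$. The function $h_*$ is bounded, and it is even under $(x,v)\mapsto(-x,-v)$. By cutting off, mollifying, and symmetrizing we find a sequence in $\X$ which is uniformly bounded and converges to $h_*$ in $H$.

\begin{remark}
Since $\int|\varphi'|v_iv_j\diff v=\rho_0\delta_{ij}$, we have $\|L_3\|^2=\int(x_1^2+x_2^2)\rho_0\diff x=I$. To first order in $\e$, the angular momentum of the perturbed galaxy is $J=\e\la h_*,L_3\ra=\e\omega I/\lambda$. This is \eqref{E:LAW}. The normalization of $u$ is arbitrary, so the angular velocity does not depend on the amplitude of the deformation.
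\end{remark}

\subsection{Stability of the waves}

\begin{theorem}[Orbital stability]\label{T:STAB}
For every $\eta>0$ there is $\delta>0$ with the following property. For every solution of the secular equation with $\|\mathring G-G_*\|\leq\delta$ there is $\vartheta\in C^1(\R)$ with $|\vartheta(0)|\leq\eta$ and
\[
\|G(\tau)-R_{\vartheta(\tau)}G_*\|+|\vartheta'(\tau)-\omega|\leq\eta,\qquad\tau\in\R .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: the distance to a five-dimensional family.}
Let $\alpha\coloneqq\omega/\lambda$ and $\tilde G\coloneqq G-G^0-\alpha L_3\in H_0'$. Since $\M L_3=0$,
\begin{align*}
\mathcal F(G)\coloneqq\la\tilde G,(\lambda-\M)\tilde G\ra
={}&\lambda\big(\|G\|^2-\|G^0\|^2-2\alpha\la G,L_3\ra+\alpha^2\|L_3\|^2\big)\\
&-\la G,\M G\ra+\la G^0,\M G^0\ra .
\end{align*}
Every term on the right is conserved, by Proposition~\ref{P:SEC}. Since $\M$ is compact and $\lambda>0$ is its largest eigenvalue on $H_0'$, $\mathcal F(G)$ is comparable to $\operatorname{dist}(\tilde G,\mathcal E)^2$. Also $\|G^0\|\leq\delta$. Hence for all $\tau$, $G(\tau)$ lies within $C\delta$ of the family
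\[
G_Q\coloneqq\alpha\,\ell\,n_3+\frac{\bar u(p)}{2\lambda}\,n\cdot Qn,\qquad Q\text{ symmetric},\ \operatorname{tr}Q=0 .
\]

\smallskip\noindent\emph{Step 2: the distance to the rotations of $G_*$.}
Let $G_j$ be solutions with $\mathring G_j\to G_*$ in $H$, and let $\tau_j\in\R$ be arbitrary. By Step~1, a subsequence of $G_j(\tau_j)$ converges in $H$ to some $G_Q$. By Proposition~\ref{P:SEC}~(a), $G_Q$ and $G_*=G_{Q_*}$ are equimeasurable with respect to $\mu$. Both are bounded, so their second and fourth moments agree.

Odd functions of $n$ integrate to zero. For traceless symmetric $Q$,
\begin{gather*}
\int(n\cdot Qn)^2\diff n=\frac2{15}\operatorname{tr}Q^2,\qquad\int(n\cdot Qn)^4\diff n=\frac4{105}(\operatorname{tr}Q^2)^2,\\
\int n_3^2\,(n\cdot Qn)^2\diff n=\frac{2\operatorname{tr}Q^2+8|Qe_3|^2}{105}.
\end{gather*}
The second moments therefore give $\operatorname{tr}Q^2=\operatorname{tr}Q_*^2$. Since $\alpha\neq0$ and $\bar u>0$, the fourth moments then give $|Qe_3|=|Q_*e_3|=0$. Hence $Q$ is conjugate to $Q_*$ by a rotation about $e_3$, that is, $G_Q=R_\theta G_*$ for some $\theta$. We conclude that for every $\eta'>0$ there is $\delta>0$ such that
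\begin{equation}\label{E:ORB}
\sup_{\tau\in\R}\min_\theta\|G(\tau)-R_\theta G_*\|\leq\eta' .
\end{equation}

\smallskip\noindent\emph{Step 3: the phase.}
Fix $0\leq\chi\in C_c^\infty(\Pa)$, $\chi\not\equiv0$, and let $\zeta\coloneqq\chi(p)(n_1+in_2)^2$. Define
\[
z(G)\coloneqq\int G\,\zeta\diff\mu,\qquad N(G)\coloneqq\int G\,\{\zeta,\Pi\K G\}\diff\mu .
\]
Then $z$ is a bounded linear form and $N$ is a bounded quadratic form on $H_0$. Along any solution, $\frac{\diff}{\diff\tau}z(G)=N(G)$. Since $\bar u>0$, we have $z(R_\theta G_*)=e^{2i\theta}z_*$ with $z_*>0$. Since $R_{\omega\tau}G_*$ is a solution, $N(R_\theta G_*)=2i\omega\,e^{2i\theta}z_*$.

If $\eta'$ is small, \eqref{E:ORB} shows that $z(G(\tau))\neq0$ and $N(G)/z(G)=2i\omega+O(\eta')$. Let $2\vartheta(\tau)$ be the continuous argument of $z(G(\tau))$ which is close to $0$ at $\tau=0$. Then $\vartheta'=\omega+O(\eta')$. Moreover, $\vartheta(\tau)$ agrees with the minimizing angle in \eqref{E:ORB} modulo $\pi$, up to an error $O(\eta')$. Since $R_\pi G_*=G_*$, the assertion follows for $\eta'$ small enough.
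\end{proof}

\subsection{Rotating galaxies}

\begin{theorem}[Non-linearly oscillating galaxies]\label{T:ROT}
Let $f_0$ be an isotropic polytrope with $0<k<\frac72$ or a King model. Let $\omega\neq0$, and define $V_*$ and $h_*$ by \eqref{E:WAVE}. For every $\eta>0$ there is $\delta>0$ such that the following holds for every admissible family whose profile satisfies
\[
\|\mathring h-h_*\|<\delta .
\]
For every $\tau_0>0$ and all sufficiently small $\e$ there is $\vartheta_\e\in C^1(\R)$ with $|\vartheta_\e(0)|\leq\eta$ and $|\vartheta_\e'-\omega|\leq\eta$ such that the solution of the Vlasov-Poisson system satisfies
\begin{equation}\label{E:ROT}
\big[U_\e(t)-U_0-\e\,R_{\vartheta_\e(\e t)}V_*\big]\leq\eta\,\e,\qquad|t|\leq\tau_0/\e .
\end{equation}
In particular, this applies to the data $f_0+\e|\varphi'|\mathring h$ for all $\mathring h$ in a non-empty open subset of $\X$.
\end{theorem}

\begin{proof}
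Let $0<\eta'\leq\eta$, and choose $\delta\leq\eta'$ according to Theorem~\ref{T:STAB} with $\eta'$ in place of $\eta$. Since $\Pi h_*=G_*$ and $h_*=\St G_*$,
\[
\|\mathring G-G_*\|\leq\delta,\qquad\|\mathring h-\St\mathring G\|\leq C\delta .
\]
Suppose the assertion fails for some $\tau_0$ along a sequence $\e\to0$. We pass to a subsequence and a solution $G$ as in Theorem~\ref{T:SECULAR}, and take the function $\vartheta$ provided by Theorem~\ref{T:STAB}. Since $\K R_\vartheta G_*=R_\vartheta V_*$, Theorem~\ref{T:SECULAR}~(c) gives
\[
\limsup_{\e\to0}\sup_{|\tau|\leq\tau_0}\big[V_\e(\tau/\e)-R_{\vartheta(\tau)}V_*\big]\leq C\eta',
\]
where $C$ depends only on $f_0$. If $\eta'$ was chosen so that $C\eta'<\eta$, this is a contradiction. The last assertion holds because $h_*$ lies in the closure of $\X$ in $H$.
\end{proof}

\begin{remark}
A diagonal argument gives $\tau_0(\e)\to\infty$ such that \eqref{E:ROT} holds for $|t|\leq\tau_0(\e)/\e$. Since $R_{\pi/2}V_*=-V_*$, the deformation changes sign after each quarter turn. By contrast, $h_*$ is a stationary solution of the linearized system \eqref{E:LIN}.
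\end{remark}

\section{The failure of uniform Landau damping}\label{S:DAMP}

Let $Y\in C_c^\infty(\R^3)$ be equal to $x_1x_2$ on $B_{R_0}$, and define
\[
\mathcal N(h)\coloneqq\int\Pi h\;\{\Pi Y,\Pi\K\Pi h\}\diff\mu,\qquad h\in L^\infty(\Omega_0).
\]
By \eqref{E:WEIGHT}, \eqref{E:ANG}, and Lemma~\ref{L:K}~(b), this is a bounded quadratic form on $L^\infty(\Omega_0)$.

\begin{theorem}[Generic absence of uniform damping]\label{T:NODAMP}
Let $f_0$ be an isotropic polytrope with $0<k<\frac72$ or a King model.
\begin{enumerate}[label=(\alph*)]
\item Consider an admissible family with $\mathcal N(\mathring h)\neq0$. There is no function $\gamma$ with $\lim_{t\to\infty}\gamma(t)=0$ such that \eqref{E:DAMP} holds along a sequence $\e\to0$, whatever the choice of $U_\e^\infty\in\dot H^1$ and $\xi_\e(t)\in\R^3$.
\item The set $\{h\in\X\mid\mathcal N(h)\neq0\}$ is open and dense in $\X$ with respect to every $C^m$-norm, $m\geq0$.
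\end{enumerate}
\end{theorem}

\begin{proof}
(a) Suppose \eqref{E:DAMP} holds along a sequence. We pass to a subsequence and a solution $G$ as in Theorem~\ref{T:SECULAR}. Fix $\tau,\tau'>0$, and let $t=\tau/\e$, $t'=\tau'/\e$. By \eqref{E:DAMP} there are translations $\xi_\e\in\R^3$ with
\[
\big\|\nabla U_0(\cdot+\xi_\e)-\nabla U_0+\e\nabla V_\e(t,\cdot+\xi_\e)-\e\nabla V_\e(t')\big\|_2=o(\e).
\]
The functions $V_\e(t)$ and $V_\e(t')$ are bounded in $\dot H^1$, and
\[
\|\nabla U_0(\cdot+\xi)-\nabla U_0\|_2\geq c\min(|\xi|,1).
\]
Hence $\xi_\e=O(\e)$, and $U_0(\cdot+\xi_\e)-U_0=\xi_\e\cdot\nabla U_0+o(\e)$ in $\dot H^1$. By Lemma~\ref{L:COMP}~(b), the sequence $V_\e(t)$ is relatively compact in $\dot H^1$, so translating it by $\xi_\e$ changes it by $o(1)$. We conclude that
\[
[V_\e(\tau/\e)-V_\e(\tau'/\e)]\to0\qquad\text{for all }\tau,\tau'>0 .
\]
By dominated convergence and Theorem~\ref{T:SECULAR}~(b), the averages of $\K G$ over any two compact intervals in $]0,\infty[$ agree modulo $Z$. As $\K G$ is even in $x$ and continuous in $\tau$, it is constant on $[0,\infty[$. By \eqref{E:KDEF}, so is
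\[
\la G(\tau),\Pi Y\ra=-a(\K G(\tau),Y).
\]
But by Proposition~\ref{P:SEC}~(b), the derivative of this function at $\tau=0$ is $\mathcal N(\mathring h)\neq0$.

(b) Openness is clear. A quadratic form which vanishes on a non-empty open set vanishes identically, so it suffices to find one $h\in\X$ with $\mathcal N(h)\neq0$. By \eqref{E:FUNK}, $\Pi Y=-\frac12\overline{r^2}\,n_1n_2$. Hence
\[
\la R_{\omega\tau}G_*,\Pi Y\ra=c_*\sin(2\omega\tau),\qquad c_*\coloneqq-\frac1{2\lambda}\int\bar u\,\overline{r^2}\diff\nu\int n_1^2n_2^2\diff n\neq0 .
\]
Differentiating at $\tau=0$ gives $\mathcal N(h_*)=2\omega c_*\neq0$. Let $h_j\in\X$ be uniformly bounded with $h_j\to h_*$ in $H$. Then $\Pi h_j$ and $\nabla_n\Pi\K\Pi h_j$ are uniformly bounded and converge in $H$. Since $1/\ell\in L^1(\mu)$, dominated convergence gives $\mathcal N(h_j)\to\mathcal N(h_*)$.
\end{proof}

\appendix

\section{Auxiliary results on small perturbations}\label{S:APP}

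\begin{lemma}\label{L:COMP}
Fix $B\geq\max f_0$, and consider integrable functions $0\leq f\leq B$ with $d(f)\leq1$.
\begin{enumerate}[label=(\alph*)]
\item For every compact $K\subset\Omega_0$,
\begin{gather*}
\|f-f_0\|_1+\|\nabla U[f]-\nabla U_0\|_2\leq C\,d(f)^{1/2},\qquad\|f-f_0\|_{L^2(K)}\leq C_K\,d(f)^{1/2},\\
\int_{|x|>R_0+1}(1+|v|^2)f\diff x\diff v\leq C\,d(f).
\end{gather*}
\item Let $\delta_j\to0$, $d(f_j)\leq C\delta_j^2$, and $g_j\coloneqq(f_j-f_0)/\delta_j$. Then there is $h\in H$ such that, along a subsequence, $g_j$ \emph{converges to the profile} $h$ in the following sense:
\begin{gather*}
g_j\rightharpoonup|\varphi'|h\ \text{ in }L^1(\R^6)\text{ and in }L^2_{loc}(\Omega_0),\qquad U[g_j]\to U_h\ \text{ in }\dot H^1,\\
\tfrac12\|h\|^2\leq\liminf_{j\to\infty}\delta_j^{-2}d(f_j).
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
The Legendre transform $\Phi^*(y)=\sup_{s\geq0}(ys-\Phi(s))$ has the derivative $\varphi(E_0-y)$. Young's inequality at $y=E_0-E+\sigma$, together with the corresponding equality for $f_0$ at $y=E_0-E$, gives the pointwise bound
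\begin{equation}\label{E:YOUNG}
\sigma(f-f_0)\leq\mathfrak d+\int_0^\sigma\big(\varphi(E-y)-\varphi(E)\big)\diff y,\qquad\sigma\in\R .
\end{equation}
For $0<\eta<|E_0|/2$ we divide phase space into three regions.

\smallskip\noindent\emph{The interior $K_\eta\coloneqq\{E\leq E_0-\eta\}$.}
Here $f_0$ is bounded away from $0$, and $\Phi''$ is positive and continuous on $]0,\infty[$. Hence $\mathfrak d\geq c_\eta(f-f_0)^2$.

\smallskip\noindent\emph{The exterior $\{E\geq E_0+\eta\}$.}
Here $f_0=0$ and $\mathfrak d\geq(E-E_0)f\geq c_\eta(1+|v|^2)f$. For a suitable fixed $\eta$ this region contains $\{|x|>R_0+1\}$, which gives the last bound in (a). Let $\rho^{e}$ be the spatial density of the part of $f$ in the exterior. The standard interpolation inequality for bounded densities gives
\[
\|\rho^e\|_1\leq C_\eta\,d(f),\qquad\|\rho^e\|_{5/3}\leq C_\eta\,d(f)^{3/5},\qquad\text{and so}\qquad\|\rho^e\|_{6/5}\leq C_\eta\,d(f)^{5/6}.
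\]

\smallskip\noindent\emph{The layer $\{|E-E_0|<\eta\}$.}
This set is bounded, uniformly in $\eta$. Put
\[
\rho^l(x)\coloneqq\int_{|E-E_0|<\eta}|f-f_0|\diff v,\qquad D(x)\coloneqq\int\mathfrak d\diff v,\qquad\kappa_\eta\coloneqq\varphi(E_0-2\eta).
\]
For $0<\sigma\leq\eta$, \eqref{E:YOUNG} with $\pm\sigma$ gives
\[
|f-f_0|\leq\mathfrak d/\sigma+\varphi(E-\sigma)-\varphi(E+\sigma).
\]
We integrate in $v$, using $\diff v=4\pi\sqrt{2E-2U_0}\diff E\leq C\diff E$, and find $\rho^l\leq D/\sigma+C\kappa_\eta\sigma$. If $D\leq\kappa_\eta\eta^2$, we optimize in $\sigma$. Otherwise we take $\sigma=\eta$ and also use $\rho^l\leq C$. In both cases,
\[
\rho^l\leq C\sqrt{\kappa_\eta D}+C\min(D/\eta,1).
\]
Since $\int D\diff x=d(f)$, the estimates for the exterior and the layer combine to
\begin{equation}\label{E:OUT}
\left\|\int_{E>E_0-\eta}|f-f_0|\diff v\right\|_{L^1\cap L^{6/5}}\leq C\sqrt{\kappa_\eta}\;d(f)^{1/2}+C_\eta\,d(f)^{5/6}.
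\end{equation}
The field of a spatial density $\rho$ is bounded in $L^2$ by $C\|\rho\|_{6/5}$. Thus (a) follows by fixing $\eta$.

For (b) we choose a subsequence such that $g_j$ converges weakly in $L^2(K_\eta)$ for every $\eta$, and we write the limit as $|\varphi'|h$. Let $\zeta$ be bounded and supported in some $K_\eta$. We use \eqref{E:YOUNG} with $\sigma=\delta_j\zeta$, integrate, and divide by $\delta_j^2$. In the limit,
\[
\int\left(\zeta h-\tfrac12\zeta^2\right)\diff\mu\leq\liminf_{j\to\infty}\delta_j^{-2}d(f_j).
\]
Taking the supremum over $\zeta$ shows that $h\in H$, with the asserted bound.

The spatial densities of $g_j\mathbf 1_{K_\eta}$ converge weakly in $L^2(B_{R_0})$, so their potentials converge strongly in $\dot H^1$. By \eqref{E:OUT}, the remaining part of $g_j$ has size at most $C\sqrt{\kappa_\eta}+C_\eta\delta_j^{2/3}$ in $L^1$, and so does its potential in $\dot H^1$. Since $\kappa_\eta\to0$ and $h\mathbf 1_{K_\eta}\to h$ in $H$ as $\eta\to0$, the claimed convergences follow.
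\end{proof}

\begin{thebibliography}{99}

\bibitem{BFH} J.~Batt, W.~Faltenbacher, E.~Horst, Stationary spherically symmetric models in stellar dynamics. \emph{Arch. Rational Mech. Anal.} 93 (1986), 159--183.

\bibitem{BT} J.~Binney, S.~Tremaine, \emph{Galactic Dynamics}, 2nd edition. Princeton University Press, 2008.

\bibitem{CWZ} D.~Cao, G.~Wang, B.~Zuo, Stability of degree-2 Rossby-Haurwitz waves. Preprint (2023).

\bibitem{CL} S.~Chaturvedi, J.~Luk, Linear and nonlinear phase mixing for the gravitational Vlasov-Poisson system under an external Kepler potential. arXiv:2409.14626.

\bibitem{CG} A.~Constantin, P.~Germain, Stratospheric planetary flows from the perspective of the Euler equation on a rotating sphere. \emph{Arch. Ration. Mech. Anal.} 245 (2022), 587--644.

\bibitem{DL} R.~J.~DiPerna, P.-L.~Lions, Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.} 98 (1989), 511--547.

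\bibitem{Eo} S.~Eo, Nonlinear phase mixing in Einstein-Vlasov system near Schwarzschild spacetime. arXiv:2609.13394.

\bibitem{FRS} E.~Faou, F.~Rousset, T.~Seetohul, Large time nonlinear dynamics close to inhomogeneous stationary states of the Vlasov-HMF model. arXiv:2609.16998.

\bibitem{FBC} J.-B.~Fouvry, B.~Bar-Or, P.-H.~Chavanis, Vector resonant relaxation of stars around a massive black hole. \emph{Astrophys. J.} 883 (2019), 161.

\bibitem{GL} Y.~Guo, Z.~Lin, Unstable and stable galaxy models. \emph{Comm. Math. Phys.} 279 (2008), 789--813.

\bibitem{GR} Y.~Guo, G.~Rein, Isotropic steady states in galactic dynamics. \emph{Comm. Math. Phys.} 219 (2001), 607--629.

\bibitem{HRSS} M.~Had\v zi\'c, G.~Rein, M.~Schrecker, C.~Straub, Damping versus oscillations for a gravitational Vlasov-Poisson system. arXiv:2301.07662.

\bibitem{HRS} M.~Had\v zi\'c, G.~Rein, C.~Straub, On the existence of linearly oscillating galaxies. \emph{Arch. Ration. Mech. Anal.} 243 (2022), 611--696; arXiv:2102.11672.

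\bibitem{HS} M.~Had\v zi\'c, M.~Schrecker, On quantitative linear gravitational relaxation. arXiv:2505.14856.

\bibitem{KT} B.~Kocsis, S.~Tremaine, A numerical study of vector resonant relaxation. \emph{Mon. Not. R. Astron. Soc.} 448 (2015), 3265--3296.

\bibitem{Ku} M.~Kunze, \emph{A Birman-Schwinger Principle in Galactic Dynamics}. Birkh\"auser, 2021.

\bibitem{LMR} M.~Lemou, F.~M\'ehats, P.~Rapha\"el, Orbital stability of spherical galactic models. \emph{Invent. Math.} 187 (2012), 145--194; arXiv:1007.4095.

\bibitem{LZ} Z.~Lin, C.~Zeng, Small BGK waves and nonlinear Landau damping. \emph{Comm. Math. Phys.} 306 (2011), 291--331.

\bibitem{LM} P.-L.~Lions, N.~Masmoudi, Une approche locale de la limite incompressible. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 329 (1999), 387--392.

\bibitem{LP} P.-L.~Lions, B.~Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov-Poisson system. \emph{Invent. Math.} 105 (1991), 415--430.

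\bibitem{Lo} G.~Loeper, Uniqueness of the solution to the Vlasov-Poisson system with bounded density. \emph{J. Math. Pures Appl.} 86 (2006), 68--79.

\bibitem{LB} D.~Lynden-Bell, The stability and vibrations of a gas of stars. \emph{Mon. Not. R. Astron. Soc.} 124 (1962), 279--296.

\bibitem{MV} C.~Mouhot, C.~Villani, On Landau damping. \emph{Acta Math.} 207 (2011), 29--201.

\bibitem{RR13} T.~Ramming, G.~Rein, Spherically symmetric equilibria for self-gravitating kinetic or fluid models in the nonrelativistic and relativistic case---a simple proof for finite extension. \emph{SIAM J. Math. Anal.} 45 (2013), 900--914.

\bibitem{RR18} T.~Ramming, G.~Rein, Oscillating solutions of the Vlasov-Poisson system---A numerical investigation. \emph{Phys. D} 365 (2018), 72--79.

\bibitem{RT} K.~P.~Rauch, S.~Tremaine, Resonant relaxation in stellar systems. \emph{New Astron.} 1 (1996), 149--170.

\bibitem{Sch} S.~Schochet, Fast singular limits of hyperbolic PDEs. \emph{J. Differential Equations} 114 (1994), 476--512.

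\bibitem{ST} S.~Sridhar, J.~R.~Touma, Stellar dynamics around a massive black hole I. Secular collisionless theory. \emph{Mon. Not. R. Astron. Soc.} 458 (2016), 4129--4142.

\bibitem{We} R.~Weder, Galaxy dynamics, gravitational Vlasov-Poisson system, Landau damping, and scattering theory. arXiv:2501.04175.

\bibitem{Yu} V.~I.~Yudovich, Non-stationary flows of an ideal incompressible fluid. \emph{Zh. Vychisl. Mat. Mat. Fiz.} 3 (1963), 1032--1066.

\end{thebibliography}

\end{document}
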